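\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,tikz-cd,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Bun}{\mathrm{Bun}}
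\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\OP}{\Omega_{\PP^1}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\tfib}{tfib}

\begin{document}
\title{The Motivic Homotopy Type of Spaces of Rational Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove motivic versions of the theorems of Segal and of Cohen, Cohen, Mann and Milgram on spaces of rational functions, a problem raised by Cazanave. Over any field, the motivic group completion of the monoid $\coprod_n\Rat_n$ of pointed rational functions is the loop space $\OP\PP^1$. Cazanave had proved the corresponding statement for homotopy classes. We also split the suspension spectrum of $\Rat_n$ into $n$ summands. After inverting the exponential characteristic, it agrees with the suspension spectrum of the scheme of square-free monic polynomials of degree $2n$. As a consequence we compute the Milnor--Witt and Witt sheaf cohomology of these schemes in terms of braid groups.
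\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Rat_n$ be the scheme of morphisms $\PP^1\to\PP^1$ of degree $n$ that fix $\infty$. Two classical theorems describe its complex points. Segal \cite{Seg79} showed that $\Rat_n(\mathbb C)\to\Omega^2_nS^2$ is an equivalence up to dimension $n$. Cohen, Cohen, Mann and Milgram \cite{CCMM} showed that $\Rat_n(\mathbb C)$ splits stably into $n$ summands. They deduced that it is stably equivalent to $\Conf_{2n}(\mathbb C)$, where $\Conf_d$ is the scheme of monic polynomials of degree $d$ without multiple roots. Vassiliev \cite{Vas} extended this equivalence to roots of higher multiplicity.

All of these schemes exist over any field $k$, and there is a tautological map of motivic spaces
\[
\iota:\Rat:=\coprod_{n\geq0}\Rat_n\longrightarrow\OP\PP^1 .
\]
In his thesis \cite{Caz09}, Cazanave conjectured that the two classical theorems have algebraic counterparts. Rational functions are the basic case of the Atiyah--Hitchin schemes that he introduced for this purpose. He gave $\Rat$ a monoid structure. He then proved that Morel's group $[\PP^1,\PP^1]$ of pointed motivic homotopy classes \cite{Mor} is the group completion of the monoid of naive homotopy classes of $k$-points of $\Rat$ \cite{Caz12}.

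On the stable side, Farb and Wolfson \cite{FW} showed that the topological equivalences are matched by equalities of point counts. They asked whether the varieties concerned are isomorphic, and Spink and Tseng \cite{ST} showed that in general they are not. Horel \cite{Hor} proved homological stability for the Voevodsky motives of the schemes $\Conf_d$. As far as we know, neither classical theorem had been established for motivic homotopy types.

Our first result is the motivic form of Segal's theorem. Write $L$ for motivic localization and $B\Rat$ for the bar construction of Cazanave's monoid. The \emph{motivic group completion} of $\Rat$ is the canonical map $\Rat\to\Omega LB\Rat$.

\begin{theorem}[see Thm.~\ref{thm:segal}]\label{intro:segal}
Let $k$ be any field. There is an equivalence of motivic spaces
\[
\Omega LB\Rat\simeq\OP\PP^1
\]
whose composite with $\Rat\to\Omega LB\Rat$ is the tautological map $\iota$.
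\end{theorem}

Group completion cannot be replaced by a connectivity estimate for each $n$; see Remark~\ref{rem:real}.

For the stable result, fix integers $\bd=(d_1,\dots,d_\ell)$ and $\bn=(n_1,\dots,n_\ell)$ with $d_i\geq0$ and $n_i\geq1$. Let $\A^\bd$ be the affine space of tuples $(f_1,\dots,f_\ell)$ of monic polynomials with $\deg f_i=d_i$. Let $\Poly^\bd_\bn\subset\A^\bd$ be the open subscheme on which no geometric point of $\A^1$ is a root of multiplicity at least $n_i$ of $f_i$ for every $i$. Thus
\[
\Rat_n\cong\Poly^{(n,n)}_{(1,1)},\qquad \Conf_d=\Poly^d_2,
\]
and $\Poly^{(n,\dots,n)}_{(1,\dots,1)}$ is the scheme of pointed maps $\PP^1\to\PP^{\ell-1}$ of degree $n$. Put
\[
r=n_1+\dots+n_\ell,\qquad N=\min_i\lfloor d_i/n_i\rfloor .
\]
We always assume $r\geq2$. Let $p$ be the exponential characteristic of $k$ and let $T=\Sigma^\infty\PP^1$.

\begin{theorem}[see Thm.~\ref{thm:split}]\label{intro:split}
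There are finite cell spectra $D_j\in\SH(k)$, independent of $\bd$ and $\bn$, with $D_0=\unit$, such that
\[
\Sigma^\infty_+\Poly^\bd_\bn\simeq\bigoplus_{j=0}^N T^{(r-2)j}\otimes D_j
\]
in $\SH(k)[1/p]$. If all $n_i$ equal $1$, the equivalence holds in $\SH(k)$.
\end{theorem}

The right side depends only on $r$ and $N$. In particular
\[
\Sigma^\infty_+\Rat_n\simeq\Sigma^\infty_+\Conf_{2n}\simeq\Sigma^\infty_+\Conf_{2n+1}
\qquad\text{in }\SH(k)[1/p].
\]
The cells of $D_j$ are explicit enough to compute cohomology. Let $\Br_j$ be the braid group on $j$ strands.

\begin{theorem}[see Thm.~\ref{thm:coh}]\label{intro:coh}
Let $M_*$ be a homotopy module over $k$. Assume that all $n_i$ equal $1$, or that $p$ acts invertibly on $M_*$. Then
\[
H^i(\Poly^\bd_\bn,M_w)\cong\bigoplus_{j=0}^N H^{i-(r-2)j}\bigl(\Br_j;M_{w-(r-1)j}(k)\bigr),
\]
where each standard generator of $\Br_j$ acts by $\epsilon=-\langle-1\rangle\in GW(k)$.
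\end{theorem}

For example, in characteristic different from $2$ the Witt sheaf cohomology of $\Conf_d$ is $\bigoplus_{j\leq d/2}H^*(\Br_j;W(k))$, with trivial action on the coefficients.

We prove the unstable theorem only for the target $\PP^1$, and we do not treat general Atiyah--Hitchin schemes.

\subsection{Outline}
A pointed rational function is a reduction of the trivial $\SL_2$-bundle on $\PP^1$ to a Borel subgroup $P$. This gives a pullback square
\[
\begin{tikzcd}
\Rat\ar[r]\ar[d]&\Bun_P\ar[d]\\
*\ar[r]&\Bun_{\SL_2}
\end{tikzcd}
\]
of stacks of bundles framed at $\infty$. If one localizes the three other corners before taking the pullback, one obtains $\OP\PP^1$. So we compute these corners.

The main one is $\Bun_{\SL_2}$. We replace it by a space of lattices, which is covered by the translates of its big cell. The translates are indexed by $\Z$. Their multiple intersections are, up to a contractible factor, products of the schemes $\Rat_n$. The \v Cech nerve of the cover is therefore a bar construction on $\Rat$, and Theorem~\ref{intro:segal} follows. The cover is the usual one of a thick affine Grassmannian \cite{Kas}, and we use its nerve as in \cite{Seg68}. The comparison of $\Bun_{\SL_2}$ with a loop space is a variant of Bachmann's theorem on affine Grassmannians \cite{Bac}, and like that theorem it rests on \cite{AHW1,AHW2}.

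Sections~\ref{sec:cube} and~\ref{sec:poly} are independent of this argument. There we resolve the complement of $\Poly^\bd_\bn$ by a cube of affine spaces that parametrize chains of divisors. This is an algebraic form of Vassiliev's resolution \cite{Vas}; its reading as a bar construction over a monoid of divisors appears in topology in \cite{RW}. We deform the cube over $\A^1$ until its attaching maps vanish, which proves Theorem~\ref{intro:split}. The cellular complexes of the summands turn out to be Salvetti's complexes \cite{Sal}, which proves Theorem~\ref{intro:coh}.

\subsection{Conventions}
Throughout, $k$ is a field. A presheaf is a presheaf of spaces on connected smooth affine $k$-schemes, and we write $F(R)$ for $F(\Spec R)$. Motivic spaces are the $\A^1$-invariant Nisnevich sheaves; they extend uniquely to all smooth $k$-schemes. The functor $L$ is a left adjoint and preserves finite products. We call $F$ \emph{contractible} if $LF\simeq*$. Limits and colimits are meant in the homotopical sense.

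\begin{center}
\begin{tabular}{ll}
$t$, $z=t^{-1}$ & coordinates on $\PP^1$, which is pointed at $\infty=[1:0]$\\
$\Omega$ & simplicial loop space\\
$\OP F$ & motivic space of pointed maps from $\PP^1$ to $LF$\\
$G$, $P$ & $\SL_2$ and its subgroup of upper triangular matrices\\
$BG$, $BP$ & the stacks of torsors under these groups\\
$\unit$, $\otimes$ & unit and smash product of $\SH$\\
$\tfib$ & total fiber of a cubical diagram\\
$[j]$ & the set $\{1,\dots,j\}$
\end{tabular}
\end{center}

\section{Preliminaries}

We state the known results on which the proofs depend.

\subsection{The Singular Construction}
For a presheaf $F$ put $\Sing F(R)=|F(R[\Delta^\bullet])|$, where $\Delta^\bullet$ is the algebraic simplex. The map $F\to\Sing F$ is a motivic equivalence.

\begin{theorem}[Asok--Hoyois--Wendt]\label{thm:ahw}
Let $H$ be $G$ or $P$, and let $R$ be a smooth $k$-algebra.
\begin{enumerate}
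\item The map $\pi_0BH(R)\to\pi_0BH(R[s])$ is a bijection.
\item The map $\Sing BH(R)\to LBH(R)$ is an equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
For $G$, part (1) is a consequence of Lindel's theorem \cite[Thm.~3.3.1]{AHW2}. For $P$ it holds because $\pi_0BP(R)=\mathrm{Pic}(R)$. Part (2) follows from (1) by \cite[Thm.~5.1.3]{AHW1}.
\end{proof}

\begin{lemma}\label{lem:real}
Let $Z_\bullet$ be a simplicial space such that the simplicial set $\pi_0Z_\bullet$ is constant. Then geometric realization preserves fiber products over $Z_\bullet$.
\end{lemma}

\begin{proof}
The hypothesis makes $Z_\bullet$ a coproduct of levelwise connected simplicial spaces. For these the statement is \cite[Lemma~5.5.6.17]{Lur}.
\end{proof}

\subsection{Compact Supports}\label{sec:compact}
We use the six operations on $\SH$; see \cite{CD,Hoy}. For a separated morphism $f:Y\to S$ of finite type, put $C_S(Y)=f_!\unit\in\SH(S)$. We omit $S$ when $S=\Spec k$. All schemes below are noetherian $k$-schemes of finite dimension. We need the following facts.
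\begin{enumerate}
\item[(C1)] $C_S$ is a contravariant functor for finite morphisms. It commutes with base change in $S$ and takes products to tensor products.
\item[(C2)] A closed subscheme $Z\subset Y$ gives a fiber sequence $C(Y\setminus Z)\to C(Y)\to C(Z)$.
\item[(C3)] For open $Y\subset\A^n$ we have $C(Y)\simeq T^{-n}\otimes\Sigma^\infty_+Y$, compatibly with inclusions.
\item[(C4)] An object of $\SH(S)$ vanishes if its pullbacks to all residue fields of $S$ vanish \cite[Prop.~B.3]{BH}.
\item[(C5)] If $f$ is a universal homeomorphism, then $f^*$ is an equivalence on $\SH(-)[1/p]$ \cite[Thm.~2.1.1]{EK}.
\end{enumerate}

\begin{lemma}\label{lem:zero}
The restriction map $C(\A^1)\to C(\{0\})$ is zero.
\end{lemma}

\begin{proof}
By (C3), the point $1\in\Gm$ gives a section of $C(\Gm)\to C(\A^1)$. Apply (C2).
\end{proof}

By Morel's theorem, $\pi_0\mathrm{End}(\unit)=GW(k)$; see \cite{Mor} and \cite[Thm.~10.12]{BH}. A finite morphism $\mu:\A^n\to\A^n$ therefore acts on $C(\A^n)=T^{-n}$ by an element $\deg\mu\in GW(k)$. It is given by the usual local formula.

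\begin{lemma}\label{lem:degree}
Suppose that the fiber of $\mu$ over $y\in\A^n(k)$ consists of rational points at which $\mu$ is \'etale. Then $\deg\mu=\sum_{\mu(x)=y}\langle\det d\mu_x\rangle$.
\end{lemma}

\begin{proof}
For a rational point $i_x:\Spec k\to\A^n$, purity identifies $i_x^!\unit$ with the inverse of the Thom spectrum of the tangent space at $x$. In the standard coordinates, the map $i_x^!\unit\to C(\A^n)$ that forgets the support is the identity of $T^{-n}$. Pullback along $\mu$ lifts to a map $i_y^!\unit\to\bigoplus_xi_x^!\unit$. Purity is natural for \'etale maps, so its components are induced by the $d\mu_x$. A linear automorphism of determinant $u$ acts on $T^{-n}$ by $\langle u\rangle$.
\end{proof}

\subsection{Homotopy Modules and Braid Groups}
A homotopy module is an object $M$ of the heart of the homotopy $t$-structure on $\SH(k)$. It determines sheaves $M_w$ of $GW(k)$-modules for $w\in\Z$, and
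\[
[\Sigma^\infty_+Y,\Sigma^i\Gm^{\wedge w}\otimes M]=H^i_{\mathrm{Nis}}(Y,M_w).
\]
Examples are the Milnor--Witt sheaves $\mathbf K^{MW}_*$, the Milnor sheaves $\mathbf K^M_*$, and the module with $M_w=\mathbf W$ for all $w$, where $\mathbf W$ is the Witt sheaf.

For $Q\subset[j-1]$, let $W_Q$ be the subgroup of the symmetric group generated by the transpositions $(a,a+1)$ with $a\in Q$. Let $W_Q(q)=\sum_{v\in W_Q}q^{\mathrm{length}(v)}$.

\begin{theorem}[Salvetti \cite{Sal}, De Concini--Salvetti \cite{DS}]\label{thm:salvetti}
Let $A$ be a $\Z[q^{\pm1}]$-module, and let each standard generator of $\Br_j$ act on $A$ by $-q$. Consider the cube indexed by the subsets $Q\subset[j-1]$ which has $A$ at every vertex, and whose map for $Q\subset Q'$ is multiplication by the polynomial $W_{Q'}(q)/W_Q(q)$. Its total complex, with the vertex $Q$ in degree $|Q|$, computes $H^*(\Br_j;A)$.
\end{theorem}

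If $Q'$ is obtained from $Q$ by merging adjacent blocks of sizes $a$ and $b$, then $W_{Q'}(q)/W_Q(q)$ is the Gaussian binomial coefficient $\binom{a+b}{a}_q$.

\section{The Monoid of Rational Functions and its Classifying Space}

\subsection{Rational Functions as Matrices}
Let $R$ be a $k$-algebra and $n\geq1$. A point of $\Rat_n(R)$ is a fraction $\alpha/\gamma$, where $\alpha\in R[t]$ is monic of degree $n$, $\deg\gamma<n$, and $\alpha,\gamma$ generate the unit ideal. There is a unique solution of $\alpha\delta-\beta\gamma=1$ with $\deg\beta<n$, and it has $\deg\delta<n-1$. We may thus identify
\[
\Rat_n(R)=\left\{m=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}\in G(R[t])\ :\
m=t^n\begin{pmatrix}1&0\\0&0\end{pmatrix}+\text{terms of lower degree}\right\}.
\]
We identify $\Rat_0$ with the identity matrix. Matrix multiplication makes $\Rat$ a graded monoid. This is the monoid of \cite{Caz12}.

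\begin{notation}
Let
\[
\OO=(1+zR[z])^{-1}R[z],\qquad\mm=z\OO,\qquad\KK=\OO[t].
\]
Then $\Spec\OO$ is the intersection of the Zariski neighborhoods of $\infty$ in $\PP^1_R$, and $\KK$ is the localization of $R[t]$ at the monic polynomials. Define presheaves of groups by
\[
K(R)=\ker\bigl(G(\OO)\to G(R)\bigr),\qquad K^+(R)=K(R)\cap P(\OO),
\]
and put
\[
\tau=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad
u(f)=\begin{pmatrix}1&0\\f&1\end{pmatrix},\qquad
K_n=K\cap\tau^nK\tau^{-n}\quad(n\geq0).
\]
For $m\in\Rat_n(R)$ let $\sigma(m)=\gamma/\alpha\in\mm$ be the slope of its first column.
\end{notation}

The group $K_n$ consists of the elements of $K$ whose lower left entry lies in $\mm^{2n+1}$. Hence
\[
K=K_0\supset K_1\supset\dots\supset K^+.
\]
The substitution $z\mapsto sz$ is an $\A^1$-homotopy from the constant map to the identity on each of these groups. So they are all contractible. Since $R[t]\cap\mm=0$, we also have $K(R)\cap G(R[t])=1$.

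\begin{lemma}\label{lem:gauss}
Let $n\geq0$.
\begin{enumerate}
\item Every $m\in\Rat_n(R)$ lies in $u(\sigma(m))\,\tau^nK^+$.
\item $\Rat_n(R)=G(R[t])\cap K\tau^nK$.
\item If $m\in\Rat_n(R)$ and $m'\in\Rat_{n'}(R)$, then $\sigma(mm')-\sigma(m)\in\mm^{2n+1}$.
\item Let $g\in K$ and $m\in\Rat_n(R)$. Then $gm\in\tau^nK$ if and only if $g\,u(\sigma(m))\in K_n$. Similarly, $gm\in\tau^nK^+$ if and only if $g\,u(\sigma(m))\in K^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the identity
\[
\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}
=u(\gamma/\alpha)\,\tau^n\begin{pmatrix}z^n\alpha&z^n\beta\\0&(z^n\alpha)^{-1}\end{pmatrix}.
\]
It gives one inclusion in (2). Conversely, let $m\in K\tau^nK$ be a polynomial matrix. If $n=0$, then $m=1$. If $n\geq1$, then $z^nm$ has entries in $\OO$ and reduces to $\mathrm{diag}(1,0)$ modulo $\mm$, so $m\in\Rat_n(R)$.

For (3), write $m=u(\sigma(m))\tau^nb$ with $b\in K^+$. The first column of $m'$ is a unit of $\KK$ times a vector $(1,f)$ with $f\in\mm$, and $b$ preserves this property. The matrix $\tau^n$ multiplies the slope by $z^{2n}$, and $u(\sigma(m))$ adds $\sigma(m)$ to it.

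Part (4) follows from (1), the definition of $K_n$, and the equality $K\cap\tau^nK^+\tau^{-n}=K^+$.
\end{proof}

\subsection{The Classifying Space}
Let $\mathcal C$ be the presheaf of categories whose objects are the integers, and whose morphisms from $a$ to $b$ form $\Rat_{b-a}$. There are no morphisms if $b<a$. Composition is multiplication. Let $\widetilde B$ be the realization of its nerve. The edges that start at the vertex $0$ give a commutative square
\begin{equation}\label{sq:bar}
\begin{tikzcd}
\Rat\ar[r,"\deg"]\ar[d]&\Z\ar[d]\\
*\ar[r,"0"]&\widetilde B.
\end{tikzcd}
\end{equation}

Consider any commutative square of presheaves with initial corner $W$ and cospan $U\to Z\leftarrow V$. We call the induced map $LW\to LU\times_{LZ}LV$ its \emph{comparison map}.

\begin{lemma}\label{lem:bar}
The comparison map of \eqref{sq:bar} is the group completion $L\Rat\to\Omega LB\Rat$.
\end{lemma}

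\begin{proof}
The group $\Z$ acts freely on the nerve of $\mathcal C$ by translation, and the quotient is the nerve of $\Rat$. So $B\Rat=\widetilde B_{h\Z}$.

Form the orbits $Y=(L\widetilde B)_{h\Z}$ in Nisnevich sheaves. There is a fiber sequence $L\widetilde B\to Y\to B\Z$. On a connected smooth scheme the sheaf $B\Z$ has value $S^1$, because $H^1_{\mathrm{Nis}}(-,\Z)$ vanishes there. Thus the base is $\A^1$-invariant with connected values, and the fiber is $\A^1$-invariant. It follows that $Y$ is $\A^1$-invariant, so $Y=LB\Rat$.

The fiber of $L\widetilde B\to Y$ over the base point is the orbit $\Z$ of the vertex $0$. Hence $\Omega Y=*\times_{L\widetilde B}\Z$. The loop defined by $m\in\Rat_n$ lifts to the edge $m$ from $0$ to $n$, which identifies the two maps.
\end{proof}

\section{Building Blocks of \texorpdfstring{$\OP\PP^1$}{the Loop Space}}

For $H=G$ or $P$, let $\Bun_H(R)$ be the groupoid of $H$-torsors on $\PP^1_R$ with a trivialization along $\infty$. We call such torsors \emph{framed}. The fiber of $BP\to BG$ is $G/P=\PP^1$. Taking pointed morphisms from $\PP^1$ gives a pullback square of presheaves
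\begin{equation}\label{sq:bun}
\begin{tikzcd}
\Rat\ar[r]\ar[d]&\Bun_P\ar[d]\\
*\ar[r]&\Bun_G.
\end{tikzcd}
\end{equation}
The top map sends $m$ to the line subbundle of the trivial bundle that is spanned over $\A^1$ by the first column of $m$.

\begin{proposition}\label{prop:square}
The natural map $L\Bun_H\to\OP BH$ is an equivalence for $H=G$ and $H=P$. The comparison map of \eqref{sq:bun} is $\iota:L\Rat\to\OP\PP^1$.
\end{proposition}

\begin{proof}
Zariski descent gives
\[
\Bun_H(R)=*\times_{BH(R)}BH(R[z])\times_{BH(R[t^{\pm1}])}BH(R[t]).
\]
Replace $R$ by $R[\Delta^\bullet]$. By Theorem~\ref{thm:ahw}(1), Lemma~\ref{lem:real} applies to both fiber products. By Theorem~\ref{thm:ahw}(2), $\Sing\Bun_H(R)$ is then given by the same formula with $LBH$ in place of $BH$. That formula computes $\OP BH(R)$. This proves the first claim.

The same two results show that $\Sing\PP^1$ is the fiber of $LBP\to LBG$. So $L\PP^1\to LBP\to LBG$ is a fiber sequence, and it remains one after applying $\OP$. The natural map from \eqref{sq:bun} to the resulting pullback square is $\iota$ on the initial corner and a motivic equivalence on the other corners.
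\end{proof}

We now compute the two right corners of \eqref{sq:bun}, starting with a common model for them.

\subsection{Lattices}
Let $X(R)$ be the set of finitely generated projective $R[t]$-submodules $\Lambda\subset\KK^2$ such that $\Lambda\otimes_{R[t]}\KK=\KK^2$ and $\bigwedge^2\Lambda=R[t]$. Gluing $\Lambda$ to $\OO^2$ gives an $\SL_2$-bundle $E_\Lambda$ on $\PP^1_R$. In this way $X(R)$ classifies $\SL_2$-bundles with a trivialization over $\Spec\OO$. The group $G(\KK)$ acts on $X(R)$.

\begin{lemma}\label{lem:X}
The map $X\to\Bun_G$ is a motivic equivalence.
\end{lemma}

\begin{proof}
The ideal $\mm$ lies in the Jacobson radical of $\OO$. So a framing lifts to a basis over $\OO$, and after rescaling one vector this basis has determinant $1$. Two such lifts differ by a unique element of $K(R)$. Thus $\Bun_G$ is the realization of the simplicial presheaf $K^\bullet\times X$. The claim follows since $K$ is contractible.
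\end{proof}

For $n\in\Z$ define subpresheaves $V_n\subset U_n\subset X$ by
\[
U_n(R)=\{gR[t]^2:g\in\tau^nK(R)\},\qquad V_n(R)=\{gR[t]^2:g\in\tau^nK^+(R)\}.
\]
Since $K(R)\cap G(R[t])=1$, a lattice $\Lambda\in U_n(R)$ has exactly one basis $g_n=g_n(\Lambda)$ in $\tau^nK(R)$. So $U_n\cong K$ and $V_n\cong K^+$ are contractible. Note that $U_n=\tau^nU_0$, and that $\Lambda\in U_0$ if and only if the framed bundle $E_\Lambda$ is trivial.

\begin{lemma}\label{lem:cover}
Every $\Lambda\in X(R)$ lies, Zariski locally on $\Spec R$, in some $U_n$.
\end{lemma}

\begin{proof}
First let $R=F$ be a field. Expand the elements of $\KK^2$ as Laurent series in $z$. Order the monomials $t^ie_1,t^ie_2$ by the exponent $i$, and break ties by $e_1>e_2$. The leading monomials of the nonzero elements of $\Lambda$ are bounded below, because sufficiently negative twists of $E_\Lambda$ have no sections.

Take a basis of $\Lambda$. If its two leading monomials involve the same $e_i$, we can lower one of them by subtracting a multiple of the other basis vector. This process terminates. So $\Lambda$ has a basis with leading monomials $t^ae_1$ and $t^be_2$. Its determinant has degree $a+b$ and is a nonzero constant, so $b=-a$.

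The leading monomial of any nonzero element of $\Lambda$ is now $t^ie_1$ with $i\geq a$, or $t^ie_2$ with $i\geq-a$. Hence $\tau^{-a}\Lambda$ meets $\mm\oplus\mm$ only in $0$. This says that $E_{\tau^{-a}\Lambda}(-1)$ has no nonzero sections. A bundle of degree $0$ on $\PP^1_F$ with this property is trivial, so $\Lambda\in U_a(F)$.

Now let $R$ be arbitrary and $x\in\Spec R$. By the case of a field, we may translate by a power of $\tau$ and assume that $E_\Lambda$ is trivial on the fiber over $x$. Its first cohomology on that fiber vanishes, so a basis of sections extends over a neighborhood of $x$. After shrinking the neighborhood, the extended sections form a basis. We may normalize this basis to agree with the framing. Its determinant is then a unit on $\PP^1$ with value $1$ at $\infty$, and so equals $1$. Thus $\Lambda$ lies in $U_0$ near $x$.
\end{proof}

\subsection{Computation of \texorpdfstring{$L\Bun_G$}{LBun(G)}}
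Let $a\leq b$ and $\Lambda\in U_a\cap U_b$. The change of basis
\[
m_{ab}(\Lambda)=g_a^{-1}g_b
\]
lies in $G(R[t])\cap K\tau^{b-a}K$. By Lemma~\ref{lem:gauss}(2) it is a point of $\Rat_{b-a}$. Clearly $m_{aa}=1$ and $m_{ab}m_{bc}=m_{ac}$.

\begin{lemma}\label{lem:inter}
For $a_0\leq\dots\leq a_l$, the map
\[
(m_{a_0a_1},\dots,m_{a_{l-1}a_l}):U_{a_0}\cap\dots\cap U_{a_l}\longrightarrow\prod_{i=1}^l\Rat_{a_i-a_{i-1}}
\]
is isomorphic to a product projection with fiber $K_{a_l-a_0}$. For $n\geq0$, the map $m_{0n}:U_0\cap V_n\to\Rat_n$ is isomorphic to a product projection with fiber $K^+$. In particular, these maps are motivic equivalences.
\end{lemma}

\begin{proof}
Translating by a power of $\tau$, we may assume $a_0=0$. A point of the intersection is then the same as a tuple $(g_0,m_1,\dots,m_l)$, with $g_0\in K$ and $m_i\in\Rat_{a_i-a_{i-1}}$, such that
\[
g_0m_1\cdots m_i\in\tau^{a_i}K\qquad(1\leq i\leq l).
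\]
Put $\sigma_i=\sigma(m_1\cdots m_i)$. By Lemma~\ref{lem:gauss}(4), the $i$-th condition says that $g_0u(\sigma_i)\in K_{a_i}$. By Lemma~\ref{lem:gauss}(3) we have $u(\sigma_i-\sigma_l)\in K_{a_i}$. Since $K_{a_l}\subset K_{a_i}$, the last condition implies all the others. Therefore
\[
(g_0,m_1,\dots,m_l)\longmapsto(g_0u(\sigma_l),m_1,\dots,m_l)
\]
is an isomorphism onto $K_{a_l}\times\prod_i\Rat_{a_i-a_{i-1}}$.

For $l=1$, Lemma~\ref{lem:gauss}(4) shows that this isomorphism carries $U_0\cap V_n$ onto $K^+\times\Rat_n$.
\end{proof}

Let $\check C_\bullet$ be the ordered \v Cech nerve of the $U_n$, so that
\[
\check C_l=\coprod_{a_0\leq\dots\leq a_l}U_{a_0}\cap\dots\cap U_{a_l}.
\]
The cocycle $m_{ab}$ defines a simplicial map from $\check C_\bullet$ to the nerve of $\mathcal C$.

\begin{proposition}\label{prop:bunG}
The maps $\widetilde B\leftarrow|\check C_\bullet|\to X\to\Bun_G$ are motivic equivalences.
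\end{proposition}

\begin{proof}
The first map is the realization of a levelwise motivic equivalence, by Lemma~\ref{lem:inter}. The last is Lemma~\ref{lem:X}.

The fiber of $|\check C_\bullet|(R)\to X(R)$ over $\Lambda$ is the nerve of the totally ordered set $\{n:\Lambda\in U_n(R)\}$. This nerve is empty or weakly contractible. So $|\check C_\bullet|$ is sectionwise equivalent to the subpresheaf $\bigcup_nU_n$ of $X$. By Lemma~\ref{lem:cover}, the inclusion of this subpresheaf is a Zariski local equivalence.
\end{proof}

\subsection{Computation of \texorpdfstring{$L\Bun_P$}{LBun(P)}}
For $\Lambda\in V_n$ the basis $g_n$ is upper triangular. So the summand $R[t]g_ne_1$ of $\Lambda$ glues with $\OO e_1$ to a line subbundle of $E_\Lambda$ of degree $-n$. This defines a map $V_n\to\Bun_P$ lying over $X\to\Bun_G$.

\begin{proposition}\label{prop:bunP}
The map $\coprod_{n\in\Z}V_n\to\Bun_P$ is a motivic equivalence.
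\end{proposition}

\begin{proof}
The homomorphism $P\to\Gm$ is a motivic equivalence, and torsors under both groups are Zariski locally trivial. The stack $B\Gm$ is already a motivic space. Hence $LBP=B\Gm$, and Proposition~\ref{prop:square} gives
\[
L\Bun_P\simeq\OP B\Gm\simeq\Z .
\]
The composite records the degree of the line subbundle. Since $V_n$ is contractible and maps to $-n$, the claim follows.
\end{proof}

\section{\texorpdfstring{$\OP\PP^1$}{The Loop Space}}

We can now compare the squares \eqref{sq:bar} and \eqref{sq:bun}.

\begin{theorem}\label{thm:segal}
Over any field there is an equivalence $L\widetilde B\simeq\OP B\SL_2$. There is also an equivalence
\[
\Omega LB\Rat\simeq\OP\PP^1
\]
under which the group completion map of $\Rat$ corresponds to $\iota$.
\end{theorem}

\begin{proof}
The first assertion combines Propositions~\ref{prop:square} and~\ref{prop:bunG}.

For the second, consider the following five commutative squares.
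\[
\begin{array}{c|cccc}
&\text{top left}&\text{top right}&\text{bottom left}&\text{bottom right}\\\hline
\text{(a)}&\Rat&\Bun_P&*&\Bun_G\\
\text{(b)}&\coprod_{n\geq0}U_0\cap V_n&\coprod_{n\in\Z}V_n&U_0&X\\
\text{(c)}&\coprod_{n\geq0}U_0\cap U_n&\coprod_{n\in\Z}U_n&U_0&X\\
\text{(d)}&\coprod_{n\geq0}U_0\cap U_n&\coprod_{n\in\Z}U_n&U_0&|\check C_\bullet|\\
\text{(e)}&\Rat&\Z&*&\widetilde B
\end{array}
\]
Square (a) is \eqref{sq:bun}, and square (e) is \eqref{sq:bar}. Squares (b) and (c) commute strictly. The homotopy in (d) is given by the $1$-simplices of $\check C_\bullet$.

There are maps of squares
\[
\text{(a)}\longleftarrow\text{(b)}\longrightarrow\text{(c)}\longleftarrow\text{(d)}\longrightarrow\text{(e)}.
\]
The first is induced by the maps $V_n\to\Bun_P$ and $X\to\Bun_G$, because (a) is a pullback. The second is the inclusion. The third is the augmentation of the \v Cech nerve. The fourth is given by the cocycle $m_{ab}$.

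We identify the map from (b) to (a) on the top left corner. Let $\Lambda\in U_0\cap V_n$. The framed bundle $E_\Lambda$ is trivialized by the basis $g_0$. Its line subbundle is spanned by $g_ne_1=g_0m_{0n}e_1$. In the basis $g_0$ this is the first column of $m_{0n}$. So the map sends $\Lambda$ to $m_{0n}(\Lambda)\in\Rat_n$.

By Lemma~\ref{lem:inter}, Propositions~\ref{prop:bunG} and~\ref{prop:bunP}, and the contractibility of $U_n$ and $V_n$, each of the four maps of squares is a motivic equivalence on every corner. So the five comparison maps are equivalent. Both routes from the top left corner of (b) to $\Rat$ are given by the maps $m_{0n}$. Hence the resulting identification of the sources of the comparison maps of (a) and (e) is the identity of $L\Rat$.

The comparison map of (a) is $\iota$, by Proposition~\ref{prop:square}. That of (e) is the group completion, by Lemma~\ref{lem:bar}.
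\end{proof}

\begin{remark}\label{rem:real}
Over $\mathbb R$, the map from $\Rat_n$ to the degree $n$ part of $\OP\PP^1$ is never surjective on $\pi_0$. Indeed, $[\PP^1,\PP^1]$ surjects onto $GW(\mathbb R)$ \cite{Mor}, so classes of degree $n$ can have arbitrarily large signature. A real rational function of degree $n$ has signature at most $n$ in absolute value.
\end{remark}

\section{Building Blocks of \texorpdfstring{$\Sigma^\infty_+\Poly^\bd_\bn$}{the Suspension Spectrum}}\label{sec:cube}

Fix $\bd$ and $\bn$ as in the introduction. Tuples of polynomials are multiplied componentwise.

\subsection{A Cube of Affine Spaces}
For a monic polynomial $h=t^a+c_1t^{a-1}+\dots+c_a$ and a parameter $y\in\A^1$, put
\[
h^{(y)}=t^a+yc_1t^{a-1}+\dots+y^ac_a,\qquad
\phi_y(h)=\bigl(h\cdot(h^{(y)})^{n_1-1},\,(h^{(y)})^{n_2},\dots,(h^{(y)})^{n_\ell}\bigr).
\]
The roots of $h^{(y)}$ are those of $h$ multiplied by $y$. We have
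\[
\phi_y(hh')=\phi_y(h)\phi_y(h'),\qquad\phi_1(h)=(h^{n_1},\dots,h^{n_\ell}).
\]

For a finite set $J$ of positive integers, let $\Fl_J$ be the scheme of families $h_\bullet=(h_a)_{a\in J}$, where $h_a$ is monic of degree $a$ and $h_a$ divides $h_b$ for $a<b$. We set $\max\emptyset=0$ and $h_0=1$. The coefficients of the successive quotients identify $\Fl_J$ with an affine space of dimension $\max J$.

For $J\subset[N]$ put
\[
Y_J=\A^{\bd-(\max J)\bn}\times\Fl_J .
\]
For $I\subset J$ define
\begin{equation}\label{eq:cube}
Y_J\longrightarrow Y_I,\qquad
(g,h_\bullet)\longmapsto\bigl(g\cdot\phi_y(h_{\max J}/h_{\max I}),\ h_\bullet|_I\bigr).
\end{equation}
Since $\phi_y$ is multiplicative, the schemes $Y_J\times\A^1$ form a cube over the line with coordinate $y$. We write $Y^0$ and $Y^1$ for its fibers at $y=0$ and $y=1$.

All maps in the cube are finite. To see this, let $f\in Y_\emptyset=\A^\bd$ be the image of $(g,h_\bullet)$. Then $g_i$ divides $f_i$ and every $h_a$ divides $f_1$. The coefficients of a monic divisor of a monic polynomial are integral over the coefficients of that polynomial. So every vertex is finite over $Y_\emptyset\times\A^1$, and hence so are the maps between vertices.

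\begin{proposition}\label{prop:resolve}
There is an equivalence $C(\Poly^\bd_\bn)\simeq\tfib_{J\subset[N]}C(Y^1_J)$ in $\SH(k)[1/p]$. If all $n_i$ equal $1$, it holds in $\SH(k)$.
\end{proposition}

\begin{proof}
The scheme $Y^1_J$ parametrizes pairs $(f,h_\bullet)$ in which $h_a^{n_i}$ divides $f_i$ for all $a\in J$ and all $i$. Let $\pi_J:Y_J^1\to\A^\bd$ be the projection and put
\[
\mathcal F=\tfib_{J\subset[N]}\pi_{J*}\unit\in\SH(\A^\bd).
\]
Over $\Poly^\bd_\bn$ the schemes $Y^1_J$ with $J\neq\emptyset$ are empty, so $\mathcal F$ restricts to $\unit$ there.

Let $x$ be a point of the complement, with residue field $\kappa$. Over $\bar\kappa$ there is a monic polynomial $h$ such that $h'^{\,n_i}$ divides $f_i$ for all $i$ exactly when $h'$ divides $h$. Its degree $a$ lies in $[N]$. The geometric points of the fiber $Y^1_{J,x}$ are the chains of divisors of $h$ with degrees in $J$. Hence for $a\notin J$ the map
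\begin{equation}\label{eq:edge}
Y^1_{J\cup\{a\},x}\longrightarrow Y^1_{J,x}
\end{equation}
is bijective on $\bar\kappa$-points. Both sides are empty if $\max J>a$. Since these are finite $\kappa$-schemes, \eqref{eq:edge} is a universal homeomorphism.

If all $n_i$ equal $1$, then \eqref{eq:edge} is an isomorphism. Indeed, $h$ then generates the ideal $(f_1,\dots,f_\ell)$ of $\kappa[t]$. So over any $\kappa$-algebra, a monic polynomial divides all $f_i$ exactly when it divides $h$, and the only monic divisor of $h$ of degree $a$ is $h$.

By proper base change and (C5), every edge in direction $a$ of the cube defining $x^*\mathcal F$ is an equivalence after inverting $p$. When all $n_i$ equal $1$, no inversion is needed. So $x^*\mathcal F=0$. By (C4), $\mathcal F$ vanishes on the closed complement of $\Poly^\bd_\bn$. It is therefore the extension by zero of $\unit$ from $\Poly^\bd_\bn$. Push forward to $\Spec k$ with compact supports.
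\end{proof}

\begin{lemma}\label{lem:deform}
There is an equivalence $\tfib_JC(Y^1_J)\simeq\tfib_JC(Y^0_J)$ in $\SH(k)$.
\end{lemma}

\begin{proof}
Let $\mathcal E=\tfib_JC_{\A^1}(Y_J\times\A^1)\in\SH(\A^1)$. Each vertex of this cube is pulled back from $k$. The pullback functor $\SH(k)\to\SH(\A^1)$ is exact and fully faithful, so its essential image is closed under finite limits. Thus $\mathcal E$ is pulled back from $k$, and its restrictions to $0$ and $1$ are equivalent. By (C1) these are the two total fibers.
\end{proof}

\subsection{Computation of the Degenerate Cube}
Put $D_0=\unit$. For $j\geq1$ define
\begin{equation}\label{eq:D}
D_j=T^{2j}\otimes\Sigma^{-1}\tfib_{J\subset[j-1]}C(\Fl_{J\cup\{j\}}),
\end{equation}
where the maps of the cube forget members of a chain. For example, $D_1=\Sigma^{-1}T=\Sigma^\infty\Gm$. Write $|\bd|=d_1+\dots+d_\ell$.

\begin{proposition}\label{prop:degenerate}
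In $\SH(k)$ we have
\[
T^{|\bd|}\otimes\tfib_{J\subset[N]}C(Y^0_J)\simeq\bigoplus_{j=0}^NT^{(r-2)j}\otimes D_j .
\]
\end{proposition}

\begin{proof}
For $0\leq j\leq N$ let $E_j=\tfib_{J\subset[j]}C(Y_J^0)$. Then $E_0=T^{-|\bd|}$. For $j\geq1$ there is a fiber sequence
\[
E_j\longrightarrow E_{j-1}\xrightarrow{\ \partial\ }Z_j,\qquad
Z_j=\tfib_{J\subset[j-1]}C(Y^0_{J\cup\{j\}}).
\]
In the cube defining $Z_j$, the maps \eqref{eq:cube} are the identity on the factor $\A^{\bd-j\bn}$, which has dimension $|\bd|-rj$. So
\[
T^{|\bd|}\otimes\Sigma^{-1}Z_j\simeq T^{(r-2)j}\otimes D_j .
\]
It remains to prove that $\partial=0$.

For $h$ of degree $a\geq1$ we have
\[
\phi_0(h)=\bigl(h\,t^{(n_1-1)a},\,t^{n_2a},\dots,t^{n_\ell a}\bigr).
\]
Since $r\geq2$, the displayed power of $t$ in the last component is positive. This includes the case $\ell=1$. Let $\psi_s(h)$ be obtained by replacing one of these factors $t$ by $t+s$. Then
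\[
\psi_0(h)=\phi_0(h),\qquad\psi_s(h)\phi_0(h')=\psi_s(hh').
\]
For $J\subset[j-1]$ consider
\[
Y^0_{J\cup\{j\}}\times\A^1\longrightarrow Y^0_J,\qquad
(g,h_\bullet,s)\longmapsto\bigl(g\cdot\psi_s(h_j/h_{\max J}),\ h_\bullet|_J\bigr).
\]
By the second identity, these morphisms form a map of cubes. They are finite, because the $g_i$, the $h_a$ and $t+s$ all divide components of $g\cdot\psi_s(h_j)\in\A^\bd$. At $s=0$ they restrict to the map of cubes that induces $\partial$.

Thus $\partial$ factors through the restriction $Z_j\otimes C(\A^1)\to Z_j\otimes C(\{0\})$. This map is zero by Lemma~\ref{lem:zero}.
\end{proof}

\subsection{Computation of the Cohomology of \texorpdfstring{$D_j$}{Dj}}
We use the coefficients $(c_1,\dots,c_a)$, in this order, as coordinates on the space of monic polynomials of degree $a$. From now on $q=\langle-1\rangle\in GW(k)$.

\begin{lemma}\label{lem:binom}
Multiplication of monic polynomials $\mu:\A^a\times\A^b\to\A^{a+b}$ has degree $\binom{a+b}{a}_q$.
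\end{lemma}

\begin{proof}
Let $n=a+b$ and $F=k(x_1,\dots,x_n)$. The preimages of $\prod_i(t+x_i)$ are $F$-rational and correspond to the subsets $I\subset[n]$ with $a$ elements. The Jacobian of the elementary symmetric functions is the Vandermonde product $\prod_{i<j}(x_i-x_j)$. By the chain rule, the Jacobian of $\mu$ at $I$ is $\prod_{i\in I,\,j\notin I}(x_i-x_j)$. By Lemma~\ref{lem:degree}, the image of $\deg\mu$ in $GW(F)$ is
\[
\sum_I\Bigl\langle\prod_{i\in I,\ j\notin I}(x_i-x_j)\Bigr\rangle .
\]

For any field $F'$ there is a specialization homomorphism $GW(F'(x))\to GW(F')$ which sends $\langle x^cv\rangle$ to $\langle v(0)\rangle$ whenever $v$ is a unit at $x=0$ \cite[Lemma~3.16]{Mor}. It is a retraction of the base change map. Specialize $x_n$, then $x_{n-1}$, and so on. The factor $x_i-x_j$ becomes $1$ if $i<j$ and $-1$ if $i>j$. Hence
\[
\deg\mu=\sum_Iq^{\#\{(i,j)\,:\,i\in I,\ j\notin I,\ i>j\}}=\binom{n}{a}_q.\qedhere
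\]
\end{proof}

\begin{proposition}\label{prop:Dj}
For every homotopy module $M$ we have
\[
[D_j,\Sigma^i\Gm^{\wedge w}\otimes M]\cong H^i(\Br_j;M_{w-j}(k)),
\]
where the standard generators of $\Br_j$ act by $\epsilon=-q$.
\end{proposition}

\begin{proof}
The case $j=0$ is clear. For $j\geq1$, filter the total fiber in \eqref{eq:D} by the cardinality of $J$. Each vertex $C(\Fl_{J\cup\{j\}})$ is $T^{-j}$. So the vertex $J$ contributes to $D_j$ the cell
\[
\Sigma^{-1-|J|}T^j=\Sigma^{|Q|}\Gm^{\wedge j},\qquad Q=[j-1]\setminus J .
\]
Maps from this cell to $\Sigma^i\Gm^{\wedge w}\otimes M$ form the group $M_{w-j}(k)$ if $i=|Q|$, and vanish otherwise. The spectral sequence of the filtration therefore consists of a single complex. It is the total complex of a cube with $M_{w-j}(k)$ at every vertex $Q$.

The blocks of $W_Q$ have as sizes the degrees of the successive quotients of a chain in $\Fl_{J\cup\{j\}}$. Adding one element to $Q$ forgets one member of the chain, and so multiplies two adjacent quotients, say of degrees $a$ and $b$. By Lemma~\ref{lem:binom} and (C1), the corresponding edge is multiplication by $\binom{a+b}{a}_q$. This is the cube of Theorem~\ref{thm:salvetti}.
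\end{proof}

\section{\texorpdfstring{$\Sigma^\infty_+\Poly^\bd_\bn$}{The Suspension Spectrum}}\label{sec:poly}

It remains to assemble the results of the previous section.

\begin{theorem}\label{thm:split}
With $D_j$ as in \eqref{eq:D}, there is an equivalence
\[
\Sigma^\infty_+\Poly^\bd_\bn\simeq\bigoplus_{j=0}^NT^{(r-2)j}\otimes D_j
\]
in $\SH(k)[1/p]$. If all $n_i$ equal $1$, it holds in $\SH(k)$.
\end{theorem}

\begin{proof}
By (C3) the left side is $T^{|\bd|}\otimes C(\Poly^\bd_\bn)$. Apply Proposition~\ref{prop:resolve}, Lemma~\ref{lem:deform} and Proposition~\ref{prop:degenerate} in turn.
\end{proof}

\begin{corollary}
In $\SH(k)[1/p]$ we have
\[
\Sigma^\infty_+\Rat_n\simeq\Sigma^\infty_+\Conf_{2n}\simeq\Sigma^\infty_+\Conf_{2n+1}.
\]
More generally, for tuples of length $\ell$ with $\ell n\geq2$,
\[
\Sigma^\infty_+\Poly^{(d,\dots,d)}_{(n,\dots,n)}\simeq\Sigma^\infty_+\Poly^{\ell d}_{\ell n}.
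\]
\end{corollary}

\begin{proof}
In the first line $r=2$ and $N=n$ for all three schemes. In the second, $r=\ell n$ and $N=\lfloor d/n\rfloor$ on both sides.
\end{proof}

The second equivalence relates the two families of varieties compared in \cite{FW}.

\begin{theorem}\label{thm:coh}
Let $M$ be a homotopy module. Assume that all $n_i$ equal $1$, or that $p$ acts invertibly on $M$. Then
\[
H^i(\Poly^\bd_\bn,M_w)\cong\bigoplus_{j=0}^NH^{i-(r-2)j}\bigl(\Br_j;M_{w-(r-1)j}(k)\bigr),
\]
where the standard generators of $\Br_j$ act by $\epsilon$.
\end{theorem}

\begin{proof}
Combine Theorem~\ref{thm:split} with Proposition~\ref{prop:Dj}, using $T=\Sigma\Gm$.
\end{proof}

\begin{corollary}
Over any field,
\[
H^i(\Rat_n,\mathbf K^{MW}_w)\cong\bigoplus_{j=0}^nH^i\bigl(\Br_j;K^{MW}_{w-j}(k)\bigr),
\]
with the generators acting by $\epsilon$. If $\operatorname{char}k\neq2$, then
\[
H^i(\Conf_d,\mathbf W)\cong\bigoplus_{j=0}^{\lfloor d/2\rfloor}H^i(\Br_j;W(k)),
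\]
with trivial action on $W(k)$.
\end{corollary}

\begin{proof}
The first formula is Theorem~\ref{thm:coh} with $\bn=(1,1)$. For the second, note that $\epsilon=1$ in $W(k)$. If $p>1$, then $p$ is odd and $4=0$ in $W(k)$, so $p$ acts invertibly on $\mathbf W$.
\end{proof}

\end{document}
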